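\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\title{\bfseries Synchronisation and minimality for typical\\ quasi-periodically forced circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $C^2$ circle diffeomorphisms under quasi-periodic forcing with a Diophantine frequency, with no assumption on the size or shape of the forcing. In every monotone one-parameter family, almost every map either has no invariant graph, or is uniformly hyperbolic, or is minimal and has finitely many strange non-chaotic attractors. For the maps $(\theta,x)\mapsto(\theta+\omega,f(x)+g(\theta))$ we also count the attractors. For every $f$ and prevalent $g$, the number of attracting points on a fibre in the third case is the order of the group of rotations that commute with $f$. Thus, if $f$ has no rotational symmetry, a strange non-chaotic attractor is typically unique and attracts Lebesgue almost every orbit, however many attracting fixed points $f$ has. This is a quasi-periodic counterpart of Antonov's theorem on synchronisation by random forcing.
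\end{abstract}

\section{Introduction}

Strange non-chaotic attractors (SNA) came to attention in the early 1980s, through Herman's non-uniformly hyperbolic $SL_2(\R)$ cocycles \cite{Her} and through the quasi-periodically forced (qpf) interval maps of Grebogi, Ott, Pelikan and Yorke \cite{GOPY}, later treated rigorously by Keller \cite{Kel}. Numerical work on forced circle maps soon suggested a simple picture, in which parameter space is shared between quasi-periodic motion, mode-locking on smooth curves, and SNA \cite{DGO}. Inside the mode-locked regions, several attractors can coexist \cite{OWGF}.

Rigorous results on non-linear circle maps with an SNA have mostly come from the multiscale method of Benedicks and Carleson \cite{BC}, which Young \cite{You} and Bjerkl\"ov \cite{Bj} adapted to quasi-periodic cocycles. J\"ager \cite{J09,J13} obtained a unique SNA and minimal dynamics for positive measure sets of frequencies or parameters; see also \cite{WJ}. His maps have one contracting and one expanding region, and some constant in their description has to be extreme. Recently Rajasekar \cite{Raj} treated maps with two attracting and two repelling fixed points, forced by a specific narrow peak. For a positive measure set of frequencies, she proved that orbits synchronise on a single discontinuous graph. Minimality is left there as an expectation, and the need for a general mechanism is emphasised.

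For independent random forcing, a general answer has long been known. Antonov \cite{Ant} showed that random circle homeomorphisms which act minimally in both time directions either are conjugate to rotations, or synchronise, or commute with a homeomorphism of finite order and synchronise modulo this symmetry; see also \cite{KN}. For quasi-periodic Schr\"odinger cocycles, there is the dichotomy of Avila and Krikorian \cite{AK}, valid at almost every energy. For non-linear qpf circle maps, the available classifications \cite{Fur,J03,JS} apply to every map but do not count the attractors, and they leave room for transitive non-minimal dynamics \cite{BCJL}.

In this article we show that the conclusions of \cite{J09,J13,Raj} need neither a special geometry nor a large constant. For typical parameters, a qpf circle diffeomorphism that has an invariant graph and is not uniformly hyperbolic is minimal (Theorem \ref{thmA}). For typical additive forcing, it synchronises unless the unforced map commutes with a non-trivial rotation (Theorem \ref{thmB}).

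Several of our tools have known models. Our critical sets play the role of those in \cite{You,Bj,J09}, but they are defined by the derivative along orbits, in the spirit of \cite{PRH}. Two of the parameter estimates are analogues of those of Wegner \cite{Weg} and Minami \cite{Min}. Removing resonances by varying the potential goes back at least to Chan \cite{Cha}, and interpolation along an orbit of the rotation is taken from Jitomirskaya \cite{Jit}. To exclude graphs with zero exponent, we combine the relation between invariant measures and increments of the rotation number \cite{DGK} with an energy argument like Kaufman's proof of the projection theorem \cite{Kau}. The linear prototypes of this last step are Kotani theory and the Deift--Simon inequality \cite{DS}.

\section{The Setting}

Let $\T=\R/\Z$, with metric $d$. A \emph{qpf circle diffeomorphism} is a $C^2$ diffeomorphism of $\T^2$ of the form
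\[
F(\theta,x)=(\theta+\omega,f_\theta(x)),
\]
whose fibre maps $f_\theta$ preserve orientation. It need not be homotopic to the identity. The frequency is always Diophantine: there are $c>0$ and $\tau\ge1$ with $d(j\omega,0)\ge c|j|^{-\tau}$ for $j\neq0$. For $z=(\theta,x)$ and $j\in\Z$, we write
\[
F^j(z)=(\theta+j\omega,x_j),\qquad x_j=f^j_\theta(x),\qquad S_j=S_j(z)=\log\partial_xf^j_\theta(x).
\]
The \emph{exponent} of an ergodic measure $\mu$ is $\int S_1\,d\mu$.

An \emph{invariant graph} is a measurable invariant set which meets almost every fibre in a finite non-empty set and cannot be split into two such sets. We ignore null sets of fibres. Each invariant graph carries one ergodic measure, and we call the graph \emph{attracting} or \emph{repelling} if the exponent of this measure is negative or positive. An attracting graph that is not a finite union of continuous curves is an SNA. We say that $F$ \emph{synchronises} if there are single-valued invariant graphs $\Phi,\Psi$ such that, for almost every $\theta$, as $j\to\infty$,
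\[
d(x_j,\Phi(\theta+j\omega))\to0\ \text{ for all }x\ne\Psi(\theta),\qquad
d(x_{-j},\Psi(\theta-j\omega))\to0\ \text{ for all }x\ne\Phi(\theta).
\]

A \emph{monotone family} is a family $(F_t)_{t\in J}$ of qpf circle diffeomorphisms with a common frequency, where $J$ is a compact interval, $(t,\theta,x)\mapsto f_{t,\theta}(x)$ is $C^2$, and $\partial_tf_{t,\theta}>0$. The basic example is $f_\theta(x)+t$.

\subsection{Discussion of the Setting}

Our main interest is in the additively forced maps
\begin{equation}\label{add}
F(\theta,x)=(\theta+\omega,\ f(x)+g(\theta)),
\end{equation}
where $f$ is an orientation preserving $C^2$ circle diffeomorphism and $g\in C^2(\T,\T)$. If $f$ is not a rotation, then the rotations that commute with $f$ form a finite cyclic group. We denote its order by $q(f)$.

There are three evident obstructions to synchronisation. First, there may be no attractor at all, as happens when $f$ is a rotation. Secondly, if $f$ has several hyperbolic attracting fixed points and $g$ is small, then these points persist as smooth attracting curves. Thirdly, if $q(f)>1$, then the attracting points on a fibre come in groups of $q(f)$, whatever the forcing. We shall see that typically there is no other obstruction.

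\section{Statement of the theorems}

\begin{theorem}\label{thmA}
Let $(F_t)_{t\in J}$ be a monotone family with Diophantine frequency. For Lebesgue almost every $t$, the map $F_t$ satisfies exactly one of the following.
\begin{enumerate}[label=(\alph*)]
\item It has no invariant graph, and it is uniquely ergodic with zero exponent.
\item It is uniformly hyperbolic: it has finitely many invariant graphs, each of them is a finite union of $C^1$ curves and has non-zero exponent, and every orbit off the repelling curves converges to the attracting curves.
\item It is minimal on $\T^2$ and has finitely many invariant graphs, all with non-zero exponent. For some $k\ge1$, almost every fibre contains exactly $k$ points of attracting graphs and $k$ points of repelling graphs, and these alternate. Every other point of such a fibre converges exponentially fast to an attracting graph under forward iteration, and to a repelling graph under backward iteration.
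\end{enumerate}
\end{theorem}

In case (c) every invariant graph is dense in $\T^2$, so the attracting graphs are SNA. The second theorem determines $k$.

\begin{theorem}\label{thmB}
Let $\omega$ be Diophantine, let $f$ be any orientation preserving $C^2$ circle diffeomorphism, and fix $g_0\in C^2(\T,\T)$ and $\kappa>0$. Put
\begin{equation}\label{probe}
g(\theta)=g_0(\theta)+t+\sum_{l\ge1}e^{-\kappa l}\bigl(s_l\cos2\pi l\theta+s_l'\sin2\pi l\theta\bigr),
\end{equation}
where $t,s_l,s_l'$ are independent and uniformly distributed in $[-1,1]$. Then, almost surely, the map \eqref{add} satisfies (a), (b) or (c), and in case (c) we have
\[
k=q(f).
\]
In particular, if $q(f)=1$, then in case (c) the map has a unique SNA and synchronises.
\end{theorem}

The following consequence shows that case (c) occurs in abundance.

\begin{corollary}\label{cor}
Suppose that $f$ has an attracting fixed point. There are $t_0,C>0$, depending only on $f$, with the following property. Let $\omega$ be Diophantine, and let $g\in C^2(\T,\T)$ satisfy $d(g(\theta),0)\le t_0$ outside a set of measure $\varepsilon$. Then for all $t\in[-t_0,t_0]$ outside a set of measure $C\varepsilon$, the map \eqref{add} with forcing $g+t$ satisfies (b) or (c). If $g$ has non-zero degree, it satisfies (c).
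\end{corollary}

\subsection{Remarks}
\begin{enumerate}[label=(\alph*)]
\item Since $g_0$ and $\kappa$ are arbitrary, the conclusion of Theorem \ref{thmB} holds for a prevalent set of $g$, in the sense of \cite{HSY}. This is so in $C^r$ for $2\le r\le\infty$, and also among functions holomorphic on a given strip.
\item The maps $f$ in \cite{Raj} have $q(f)=1$, and the peak used there satisfies the hypothesis of Corollary \ref{cor} with small $\varepsilon$. Our results do not formally contain the theorem of \cite{Raj}, which concerns $C^1$ maps and one explicit forcing. Instead, they cover every Diophantine frequency, every $C^2$ map $f$ and typical forcing of any shape.
\item Theorem \ref{thmA} needs no genericity of the family. It applies to the forced Arnold map with any $C^2$ forcing, and to the second iterate of a projective Schr\"odinger cocycle with $C^2$ potential, parametrised by the energy.
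\item We do not analyse case (a) further. In particular, we do not know whether these maps are typically minimal or smoothly linearisable.
\end{enumerate}

\section{Overview of the Paper}

The proofs rest on the shape of the function $j\mapsto S_j$. Uniform hyperbolicity fails when this function has arbitrarily deep valleys, that is, when strong contraction is followed by strong expansion. Section \ref{prelim} contains the notation and two standard facts.

In Sections \ref{slow} and \ref{struct} we study a single map that has no zero exponent and for which deep valleys are rare. Section \ref{slow} shows that long orbit segments without deep valleys follow the invariant graphs. In Section \ref{struct} we find an isolated valley, near which the attractors and repellers are well approximated by smooth curves. One attracting curve crosses a repelling one there. Since attractors and repellers alternate, all $k$ pairs must cross at the same place.

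Section \ref{param} contains the parameter exclusions, and Section \ref{final} completes the proofs. The images of the crossing curves sweep out whole fibres, which gives minimality. For typical forcing, simultaneous crossings are only possible if $f$ has a symmetry.

\section{Preliminaries}\label{prelim}

\subsection{Notations}

Lebesgue measure is denoted by $|\cdot|$. We fix $L\ge2$ that bounds $|\log\partial_xf_\theta|$, the first and second derivatives of the fibre maps and their inverses in all variables, and, for a family, $1/\partial_tf_{t,\theta}$. The letters $C,c$ denote positive constants that may change from line to line. When we compare nearby orbits, we use lifts of the fibre coordinate that depend continuously on $\theta$ and on the parameters. Since $F^{-1}$ is also a qpf circle diffeomorphism, every statement has a time-reversed version.

An \emph{orbit over} $\theta$ is an orbit that lies in the fibre of $\theta$ at time $0$. On a given time interval, its \emph{rise} is $\max_{i\le j}(S_j-S_i)$ and its \emph{fall} is $\max_{i\le j}(S_i-S_j)$. A \emph{valley of depth} $D$ is a triple of times $i<j<l$ with
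\[
S_i-S_j\ge D\quad\text{and}\quad S_l-S_j\ge D.
\]
Its \emph{bottom} is $j$ and its \emph{width} is $l-i$. It is \emph{reduced} if $S_j\le S<S_j+D$ at all times strictly between $i$ and $l$. Every valley contains a reduced valley of the same depth. Each half of a reduced valley lasts at least $D/L$ steps, and $S$ varies by at most $D+L$ on it.

\begin{itemize}
\item $V(N,D)$ is the set of $\theta$ for which there are $x$ and $1\le p,p'\le N$ with $S_{-p}(\theta,x)\ge D$ and $S_{p'}(\theta,x)\ge D$.
\item $B(N,D)\subset V(N,D)$ is the set of $\theta$ over which some orbit has a reduced valley of depth $D$ and width at most $N$, with bottom at time $0$.
\item The \emph{critical sets} are $B_D=\bigcup_NB(N,D)$. They decrease as $D$ increases.
\end{itemize}

\subsection{Invariant graphs}

\begin{proposition}\label{graphs}
\begin{enumerate}[label=(\roman*)]
\item If $F$ has no invariant graph, it is uniquely ergodic with zero exponent. Otherwise, every ergodic measure is carried by an invariant graph.
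\item Suppose that no ergodic measure has zero exponent. Then there are finitely many ergodic measures. Let $A$ and $R$ be the unions of the attracting and of the repelling graphs. For some $k\ge1$ and almost every $\theta$, the fibres $A_\theta$ and $R_\theta$ have $k$ points each and alternate. Each component of $\T\setminus R_\theta$ is attracted exponentially fast to the point of $A_\theta$ that it contains, and symmetrically for $F^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) goes back to Furstenberg \cite{Fur}. See \cite[Theorem 2.8 and Corollary 2.9]{J03}, whose proofs do not use the homotopy class.

For (ii), fix an invariant graph $\Gamma$. The closed arcs between consecutive points of $\Gamma$ form an interval bundle over the ergodic base $\Gamma$, and $F$ acts on it by increasing maps. Every other invariant graph is a section of this bundle, because the quantiles of its conditional measures are invariant sections. By ergodicity, two distinct invariant sections are strictly ordered almost everywhere. By recurrence, they are not asymptotic in either time direction.

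On the other hand, almost every point of an attracting graph has a neighbourhood in its fibre which is contracted exponentially. The same holds for repelling graphs under $F^{-1}$. Hence no strictly monotone sequence of invariant sections exists, since its limit would be an invariant graph. This proves finiteness. The end points of the maximal exponentially contracted interval around an attracting graph form invariant sections. They must be the neighbouring graphs, which therefore are not attracting. The argument for repelling graphs is symmetric.
\end{proof}

\subsection{Estimates}

\begin{lemma}\label{cont}
Consider an orbit with rise at most $H$ on $[0,N]$, and let $\varepsilon\le cN^{-2}e^{-H}$, with $c=c(L)$ small. Move the initial point by at most $\varepsilon$, and each of the $N$ fibre maps by $O(\varepsilon)$ in the $C^1$ norm. Then the new orbit satisfies, for $0\le j\le N$,
\[
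|x_j'-x_j|\le CNe^H\varepsilon,\qquad|S_j'-S_j|\le CN^2e^H\varepsilon\le1 .
\]
If only the initial point is moved, it suffices to assume that $S_j\le H$ for $0\le j\le N$, and then $|x_j'-x_j|\le e^{S_j+1}\varepsilon$.
\end{lemma}

\begin{proof}
Put $y_j=x_j'-x_j$. Then $y_{j+1}=\exp\bigl(S_{j+1}-S_j+O(|y_j|)\bigr)y_j+O(\varepsilon)$. As long as $\sum_{i<j}|y_i|$ is small, this gives $|y_j|\le C\varepsilon\sum_{i\le j}e^{S_j-S_i}$. The bounds follow by induction. If the maps are not changed, only the term $i=0$ is present.
\end{proof}

\section{Mechanism of slow returns}\label{slow}

In this section and the next, $F$ satisfies two conditions.
\begin{description}
\item[(H)] No ergodic measure has zero exponent.
\item[(W)] There is $C$ such that $|V(N,D)|\le CN^9e^{-D}$ for all $N\ge1$ and $D\ge0$.
\end{description}
Both are preserved by time reversal. We fix $\chi>0$ smaller than the modulus of every exponent, and we put
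\[
\delta=10^{-4},\qquad\gamma=1-\delta/2 .
\]
An orbit segment of length $n$ is \emph{contracting} if its rise is at most $n^{1-\delta/4}$, and \emph{expanding} if its fall is at most $n^{1-\delta/4}$. In particular, a long segment with rise $O(n^\gamma)$ is contracting.

\subsection{Returns to the critical sets}

\begin{lemma}\label{count}
For $D\ge1$, any $n$ consecutive points of an orbit of the rotation include at most $CN^{11}(1+ne^{-D/\tau})$ points of $B(N,D)$.
\end{lemma}

\begin{proof}
Let $\varrho=cN^{-2}e^{-D}$. Lemma \ref{cont}, applied to the two halves of a reduced valley, shows that the $\varrho$-neighbourhood of $B(N,D)$ lies in $V(N,D-1)$. By (W), a $\varrho$-separated subset of $B(N,D)$ has at most $CN^{11}$ points. Hence $B(N,D)$ is covered by $CN^{11}$ intervals of length $e^{-D}$. By the Diophantine condition, successive visits to such an interval are at least $ce^{D/\tau}$ steps apart.
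\end{proof}

\begin{proposition}\label{pure}
\begin{enumerate}[label=(\roman*)]
\item Every weak limit of empirical measures of contracting segments, with lengths tending to infinity, is a convex combination of attracting ergodic measures. The same holds for expanding segments and repelling measures.
\item For large $n$, we have $S_n\le-\chi n$ on every contracting segment $[0,n]$, and $S_n\ge\chi n$ on every expanding one. In particular, $S$ varies by more than $n^{\gamma}$ on every segment of length $n$.
\item For $D\ge1$ we have $|B_D|\le CD^{225}e^{-D}$, and any $n$ consecutive points of an orbit of the rotation include at most $CD^{275}(1+ne^{-D/\tau})$ points of $B_D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $u(D)$ be the largest number of valleys of depth $D$, with disjoint interiors, that an orbit can have within $2n$ steps. For a given orbit and $\ell\le n/2$, put
\[
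p(\ell)=\frac1{n\ell}\sum_{j=0}^{n-1}(S_{j+\ell}-S_j)^+ .
\]
For real $a,b$, the quantity $a^++b^+-(a+b)^+$ equals $\min(|a|,|b|)$ if $a$ and $b$ have opposite signs, and it vanishes otherwise. Apply this to the increments of $S$ over $[j,j+\ell]$ and $[j+\ell,j+2\ell]$. If they have opposite signs and both exceed $\sqrt\ell$ in modulus, they form a valley or a peak. There is a valley between any two disjoint peaks, so this happens for at most $2u(\sqrt\ell)+1$ values of $j$ in each residue class modulo $2\ell$. Therefore
\begin{equation}\label{dyad}
p(\ell)-p(2\ell)\le\ell^{-1/2}+C\ell\,\bigl(u(\sqrt\ell)+1\bigr)/n .
\end{equation}

We first prove (i) for segments with rise at most $n^{1/25}$. At most $2n/\ell^2$ disjoint valleys have width above $\ell^2$. Counting the others by Lemma \ref{count}, we get $u(\sqrt\ell)\le Cn\ell^{-2}+C\ell^{22}$. Sum \eqref{dyad} over the powers of $2$ from a fixed $\ell_0$ up to $\ell_1\asymp n^{1/24}$. Since
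\[
p(\ell_1)\le n^{1/25}/\ell_1+L\ell_1/n\to0,
\]
every limit measure $\mu$ satisfies $\int S_{\ell_0}^+/\ell_0\,d\mu\le C\ell_0^{-1/2}$. Letting $\ell_0\to\infty$, we see from the ergodic theorem that $\mu$ gives no weight to repelling measures. By (H), it is a combination of attracting ones.

This conclusion and its time-reversed version show that $S$ varies by more than $n^{1/25}$ on every long segment of length $n$. Hence a reduced valley of depth $D$ has width at most $CD^{25}$. Now (iii) follows from (W) and Lemma \ref{count}.

By (iii), $u(D)\le CD^{275}(1+ne^{-D/\tau})$. For $D>\tau\log n$ we use $u(D)\le u(\tau\log n)$ instead. Thus the right side of \eqref{dyad} is at most $C\ell^{-1/2}+C\ell(\log n)^{275}/n$. We can now repeat the summation with $\ell_1\asymp n^{1-\delta/8}$, and $p(\ell_1)\to0$ for contracting segments. This proves (i). Part (ii) follows by integrating $S_1$ against the empirical measures.
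\end{proof}

We shall often apply (i) to several segments at once, lying over the same base point or over base points whose distance tends to zero. Any limit of their joint empirical measures has Lebesgue measure as its $\theta$-marginal. Almost surely, the contracting coordinates lie in $A_\theta$ and the expanding ones in $R_\theta$. Since $A_\theta\cap R_\theta=\emptyset$, a weak inequality between a contracting and an expanding coordinate is almost surely strict in the limit.

\subsection{Good fibres}

Let $G_n$ be the set of $\theta$ such that, on the time interval $[-n,n]$, every orbit in $A$ over $\theta$ has rise at most $n^\gamma$, and every orbit in $R$ over $\theta$ has fall at most $n^\gamma$. Here we discard an invariant null set, so that Proposition \ref{graphs} and the ergodic theorem apply to all these orbits.

\begin{lemma}\label{good}
For large $n$ we have $|\T\setminus G_n|\le e^{-n^\gamma/2}$. If $\theta\in G_n$, then the points of $A_\theta\cup R_\theta$ are at least $e^{-2n^\gamma}$ apart.
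\end{lemma}

\begin{proof}
Put $D=n^\gamma$, and suppose that an orbit in $A$ has $S_l-S_j>D$ for some $-n\le j<l\le n$. Since $S_i\to+\infty$ as $i\to-\infty$, the minimum of $S$ on $(-\infty,l]$ is attained, say at time $l-s$. This time is the bottom of a reduced valley of depth $\max(D,s^\gamma)$, by Proposition \ref{pure}(ii). Hence $\theta+(l-s)\omega\in B_{\max(D,s^\gamma)}$. Summing the bound in Proposition \ref{pure}(iii) over $l$ and $s$ gives measure at most $n^Ce^{-D}$. Orbits in $R$ are treated by time reversal.

For $\theta\in G_n$ we have $S_n\le-\chi n$ on $A_\theta$ and $S_n\ge\chi n$ on $R_\theta$. By Lemma \ref{cont}, these two sets are at distance at least $e^{-2n^\gamma}$. The rest follows because they alternate.
\end{proof}

Let $X$ be a closed invariant set that contains an attracting graph. By ergodicity, $A_\theta\cap X_\theta$ has the same number $k_X\ge1$ of points for almost every $\theta$. We discard the exceptional fibres from the sets $G_n$ as well. The next lemma shows that there are no more than $k_X$ contracting channels near $X$.

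\begin{lemma}\label{ghost}
There is $\varepsilon>0$ such that the following holds for large $n$. Suppose that no orbit over $\theta$ has a valley of depth $n^\gamma$ in $[0,n]$. Suppose that $k_X+1$ orbits over $\theta$ have rise at most $n^\gamma$ on $[0,n]$ and stay within $\varepsilon$ of $X$ on $[0,n]$. Then two of them are within $e^{-\chi n/4}$ of each other at time $n$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $n\to\infty$ and $\varepsilon\to0$. By the mean value theorem, each of the $k_X+1$ arcs between consecutive orbits contains an orbit with $S_n\ge-\chi n/4$. Let $S$ attain its maximum along such an orbit at time $b\in[0,n]$. As there are no valleys of depth $n^\gamma$, the fall on $[0,b]$ and the rise on $[b,n]$ are at most $n^\gamma$. If $b\le n/2$, then $[b,n]$ is contracting, and so $-\chi n/4\le Lb-\chi(n-b)$. In either case $b\ge cn$.

Thus on $[0,cn]$ we have $k_X+1$ contracting segments, separated by $k_X+1$ expanding ones. A limit of their joint empirical measures yields $k_X+1$ distinct points of $A_\theta\cap X_\theta$ for almost every $\theta$. This is a contradiction.
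\end{proof}

\section{Structure of critical sets}\label{struct}

\subsection{The empty case}

\begin{proposition}\label{empty}
If $B_D=\emptyset$ for some $D$, then $F$ satisfies (b).
\end{proposition}

\begin{proof}
We use the theorem of Sturman and Stark \cite{SS}, together with the regularity result of \cite{St}: a non-empty compact invariant set whose ergodic measures all have negative exponent is uniformly attracting, and is a finite union of disjoint $C^1$ curves transverse to the fibres.

Along a typical orbit of an attracting graph, $S_i\to+\infty$ as $i\to-\infty$. A rise of $D$ would therefore create a valley of depth $D$. Hence $S_n\le D$ on the support of its measure, for all $n\ge0$. By (H), all ergodic measures on this support have negative exponent, so the support is a finite union of $C^1$ curves. The same holds for repelling graphs. Finally, the complement of the basins of the attracting curves is compact and invariant, and it carries only repelling measures. By the same theorem, it is the union of the repelling curves.
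\end{proof}

\subsection{Isolated critical points}

For the rest of this section, all the sets $B_D$ are non-empty. Let $m_i=2^{(1+5\delta)^i}$. To each $m\in\{m_i\}$ we associate the scales
\begin{equation}\label{scales}
h=m^{1+\delta},\quad n=\lfloor m^{1+2\delta}\rfloor,\quad Q=\lfloor m^{1+3\delta}\rfloor,\quad M=\lfloor m^{1+4\delta}\rfloor,\quad N=m^{1+5\delta},
\end{equation}
and the numbers
\[
H=7Lm,\qquad\xi=e^{-M^\gamma/2},\qquad\zeta=\xi^{1/3}.
\]
In the list $m,h,n,Q,M,N$, the $\gamma$-th power of each scale exceeds the preceding scale by a positive power of $m$. Asymptotic notation refers to $m\to\infty$, and powers of $N$ are absorbed in $e^{O(m)}$.

\begin{lemma}\label{isolated}
For infinitely many $m\in\{m_i\}$ there is $\theta_c\in B_N$ such that no orbit over $\theta_c$ has a valley of depth $6Lm$ contained in $[-N,0]$ or in $[0,N]$.
\end{lemma}

\begin{proof}
Call $\theta\in B_{m_{i+1}}$ isolated if $\theta+j\omega\notin B_{m_i}$ whenever $5m_i\le|j|\le m_{i+1}$. An isolated point has the required property with $m=m_i$, because each half of a reduced valley of depth $6Lm$ lasts at least $6m$ steps.

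Suppose that there are no isolated points for $i\ge p$, where $p$ is large. We claim that for $i\ge p$ and $\theta\in B_{m_i}$, at least $2^{i-p}$ of the points $\theta+j\omega$ with $|j|\le2m_i$ lie in $B_{m_p}$. This follows by induction. Indeed, a point of $B_{m_{i+1}}$ yields two points of $B_{m_i}$ on its orbit, namely itself and another point between $5m_i$ and $m_{i+1}$ steps away.

Take the largest $i$ with $m_i\le e^{m_p/\tau}$. Then $(1+5\delta)^{i-p}\ge m_p^{1/2}$, and so $2^{i-p}\ge m_p^{600}$. But Proposition \ref{pure}(iii) allows at most $Cm_p^{275}$ such points.
\end{proof}

\subsection{Crossing of attractors and repellers}

Fix a closed invariant set $X$ that contains an attracting graph.

\begin{proposition}\label{cross}
For all large $m$ as in Lemma \ref{isolated}, there are a point $\theta_*\in G_{4M}$ and real $C^1$ functions $\alpha_i,\beta_i$, $i\in\Z$, on $I=[\theta_*-e^{-h},\theta_*+e^{-h}]$ with the following properties. We write $G=I\cap G_{4M}$.
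\begin{enumerate}[label=(\roman*)]
\item The orbit of $(\theta,\alpha_i(\theta))$ has rise at most $H+2$ on $[-2M,0]$, and its fibre coordinate at time $-2M$ does not depend on $\theta$. The orbit of $(\theta,\beta_i(\theta))$ has fall at most $H+2$ on $[0,2M]$, and its fibre coordinate at time $2M$ does not depend on $\theta$. These segments, and the derivatives $\alpha_i',\beta_i'$, are $e^{O(m)}$-Lipschitz functions of $\theta$.
\item For $\theta\in G$, the lifts of $A_\theta$ and $R_\theta$ to $\R$ have increasing enumerations $a_i(\theta)$ and $r_i(\theta)$ such that the orbits of $a_i(\theta)$ and $\alpha_i(\theta)$ are $e^{-\chi M/5}$-close on $[-M,0]$, and those of $r_i(\theta)$ and $\beta_i(\theta)$ are $e^{-\chi M/5}$-close on $[0,M]$. If $a_i(\theta_*)\in X_{\theta_*}$, then $a_i(\theta)\in X_\theta$.
\item $|\alpha_i(\theta_*)-\beta_i(\theta_*)|\le\zeta$ for every $i$.
\item There are $\theta_-,\theta_+\in G\cap G_n$ such that, for every $i$,
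\[
r_{i-1}(\theta_-)<a_i(\theta_-)<r_i(\theta_-),\qquad r_i(\theta_+)<a_i(\theta_+)<r_{i+1}(\theta_+).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{good}, we can choose $\theta_*\in G_{4M}$ with $|\theta_*-\theta_c|\le\xi$.

\medskip\noindent\textit{Step 1: orbits over $I$.}
No orbit over a point $\theta\in I$ has a valley of depth $H$ in $[-N,0]$ or in $[0,N]$. Indeed, Lemma \ref{cont} would carry a reduced valley of depth $H$ to a valley of depth $H-1$ over $\theta_c$.

Let $\theta\in G$ and consider an orbit in $A$. It is contracting on $[-4M,-2M]$, so $S_{-4M}\ge S_{-2M}+2\chi M$. As its rise is at most $(4M)^\gamma$, we get $S_{-4M}\ge S_l$ for all $l\in[-2M,0]$. A rise of $H$ on $[-2M,0]$ would therefore create a valley of depth $H$. So orbits in $A$ have rise at most $H$ on $[-2M,0]$. Likewise, orbits in $R$ have fall at most $H$ on $[0,2M]$.

We record a consequence.
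\begin{quote}
$(*)$ If $\theta\in G$, then every orbit over $\theta$ with rise at most $H+2$ on $[-2M,0]$ is $e^{-\chi M/5}$-close on $[-M,0]$ to an orbit in $A$. If it is $o(1)$-close to $X$ on $[-2M,0]$, then this orbit in $A$ lies in $X$.
\end{quote}
To see this, apply Lemma \ref{ghost} on $[-2M,-M]$ to the given orbit together with the $k$ orbits in $A$, or with the $k_X$ orbits in $A\cap X$. Two of these are $e^{-\chi M/4}$-close at time $-M$. By Lemma \ref{cont}, they are $e^{-\chi M/5}$-close on $[-M,0]$. By Lemma \ref{good}, they are not two distinct orbits in $A$.

\medskip\noindent\textit{Step 2: proof of (i) and (ii).}
Enumerate the lifts of $A_{\theta_*}$ and $R_{\theta_*}$ increasingly as $a_i$ and $r_i$, and put
\[
\alpha_i(\theta)=f^{2M}_{\theta-2M\omega}\bigl(f^{-2M}_{\theta_*}(a_i)\bigr),\qquad
\beta_i(\theta)=f^{-2M}_{\theta+2M\omega}\bigl(f^{2M}_{\theta_*}(r_i)\bigr).
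\]
Along the orbit of $(\theta,\alpha_i(\theta))$, the chain rule gives
\[
\alpha_i'(\theta)=\sum_{j=-2M+1}^{0}e^{-S_j}\,(\partial_\theta f)_{\theta+(j-1)\omega}(x_{j-1}),
\]
and there is a similar formula for $\beta_i'$. Now (i) follows from Step 1 and Lemma \ref{cont}.

For $\theta\in G$, let $a_i(\theta)$ be the lifted point of $A_\theta$ that $(*)$ attaches to $\alpha_i(\theta)$. Suppose that $a_i(\theta)=a_{i'}(\theta)$ with $i\ne i'$. By (i), the orbits of $a_i$ and $a_{i'}$ over $\theta_*$ are then $e^{-h+O(m)}$-close at time $-M$. By Lemma \ref{cont} and Proposition \ref{pure}(ii), they are $e^{1-\chi M}$-close at time $0$, which contradicts Lemma \ref{good}. So the points $a_i(\theta)$ are distinct. They increase with $i$, because the $\alpha_i(\theta)$ do, and $a_{i+k}(\theta)=a_i(\theta)+1$. Hence they enumerate the lift of $A_\theta$. The assertion about $X$ follows from $(*)$, and repellers are treated by time reversal.

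\medskip\noindent\textit{Step 3: one close pair.}
Let $(\theta_c,x_c)$ be the bottom of a reduced valley of depth $N$. Along its orbit, $S\ge0$ on $[-N/L,N/L]$. By Proposition \ref{pure}(ii), the maximum of $S$ on $[-N/L,0]$ exceeds $2LM$, so it is attained before time $-2M$. By Lemma \ref{isolated}, the rise on $[-2M,0]$ is then at most $6Lm$. Move this segment from $\theta_c$ to $\theta_*$ by Lemma \ref{cont}, and apply $(*)$. We find that $x_c$ is within $\xi e^{O(m)}$ of $A_{\theta_*}$. By time reversal, it is equally close to $R_{\theta_*}$. After renumbering, the functions $\Delta_i=\alpha_i-\beta_i$ satisfy
\begin{equation}\label{close}
|\Delta_0(\theta_*)|\le\xi e^{O(m)} .
\end{equation}

\medskip\noindent\textit{Step 4: transversality and separation.}
For $h\le D\le\chi M$ we claim that
\begin{equation}\label{near}
\bigl|\{\theta\in I:\ |\alpha_i(\theta)-\beta_j(\theta)|\le e^{-D}\text{ for some }i,j\}\bigr|\le M^Ce^{-D}.
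\end{equation}
Let $\theta$ be in this set and put $D'=D-3\log M$. We have $S_{-2M}\ge2\chi M$ at $\alpha_i(\theta)$ and $S_{2M}\ge2\chi M$ at $\beta_j(\theta)$. Apply Lemma \ref{cont} to the orbit of $\beta_j(\theta)$, up to the first time at which $S\ge D'+1$. It shows that $S\ge D'$ at that time for $\alpha_i(\theta)$. Thus $\theta\in V(2M,D')$, and (W) gives \eqref{near}.

Suppose that $|\Delta_0'(\theta_*)|\le e^{-2h}$. Then, by (i) and \eqref{close}, $|\Delta_0(\theta)|\le e^{-3h}$ whenever $|\theta-\theta_*|\le e^{-2h}$. This contradicts \eqref{near}. Using (i) again, we obtain
\begin{equation}\label{trans}
|\Delta_0'(\theta)|\ge\tfrac12e^{-2h}\qquad\text{for }|\theta-\theta_*|\le e^{-3h}.
\end{equation}

Next we show that
\begin{equation}\label{sep}
r_{i+1}-r_i\ge e^{-2h}\qquad\text{for every }i.
\end{equation}
Suppose this fails for some $i$. Let $p$ be the first time at which the orbits of $r_i$ and $r_{i+1}$ over $\theta_*$ are more than $e^{-h/2}$ apart. Up to time $\min(p,2M)$, the distortion between them is at most $1$. Since $r_{i+1}-r_i\ge e^{-8M^\gamma}$ and $S_{2M}\ge2\chi M$ at $r_i$, we get $p\le2M$ and $S_p\ge3h/2-1$ at $r_i$. For every $\theta\in I$, the orbits of $\beta_i(\theta)$ and $\beta_{i+1}(\theta)$ are $Ce^{-h/2}$-close at time $p$, by (i). Lemma \ref{cont}, applied backwards from time $p$, gives $\beta_{i+1}(\theta)-\beta_i(\theta)\le Ce^{-2h}$. For $\theta\in G$ there is an attracting point between $r_i(\theta)$ and $r_{i+1}(\theta)$. So some $\alpha_j(\theta)$ is within $Ce^{-2h}$ of $\beta_i(\theta)$. As $|G|\ge e^{-h}$, this contradicts \eqref{near}.

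\medskip\noindent\textit{Step 5: proof of (iii) and (iv).}
Let $\varrho$ be $\xi^{1/2}$ or $e^{-3h}$. By Lemma \ref{good}, there is a point of $G$ on each side of $\theta_*$, at a distance between $\varrho/2$ and $\varrho$ from it. For $\varrho=e^{-3h}$, these two points can be taken in $G_n$ as well. By \eqref{close}, \eqref{trans} and (ii), the difference $a_0(\theta)-r_0(\theta)$ has opposite signs at the two points.

Since $A_\theta$ and $R_\theta$ alternate, the sign of $a_i(\theta)-r_i(\theta)$ does not depend on $i$. For $\varrho=\xi^{1/2}$, it follows from (i) and (ii) that $|\Delta_i(\theta_*)|\le\xi^{1/2}e^{O(m)}\le\zeta$ for every $i$. This is (iii).

For $\varrho=e^{-3h}$, we have $|a_0(\theta)-r_0(\theta)|\le e^{-3h+O(m)}$ at both points. By \eqref{sep}, this implies $r_{-1}(\theta)<a_0(\theta)<r_1(\theta)$ there. Call $\theta_-$ the point at which $a_0(\theta)<r_0(\theta)$, and $\theta_+$ the other one. Then (iv) holds for $i=0$, and by alternation it holds for every $i$.
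\end{proof}

We now follow the curves $\alpha_i$ for $n$ further steps. Put
\[
x^i_s(\theta)=f^s_\theta(\alpha_i(\theta)),\qquad 0\le s\le n .
\]
The next lemma says that, between $\theta_-$ and $\theta_+$, each of these curves moves from one attractor to the next.

\begin{lemma}\label{sweep}
Choose $s$ uniformly in $\{0,\dots,n-1\}$, and consider the law of
\[
\bigl(\theta_*+s\omega,\ (x^i_s(\theta_-))_i,\ (x^i_s(\theta_+))_i\bigr),
\]
modulo a common integer translation of the fibre coordinates. Let $\Pi$ be a limit of these laws as $m\to\infty$. Its first marginal is Lebesgue measure. For $\Pi$-almost every $(\theta,(a^-_i),(a^+_i))$, the sequence $(a_i^-)$ is an increasing enumeration of the lift of $A_\theta$, and $a_i^+=a_{i+1}^-$.
\end{lemma}

\begin{proof}
By Proposition \ref{cross}(ii), $x^i_s(\theta_\pm)$ is within $e^{Ln-\chi M/5}=o(1)$ of the orbit of $a_i(\theta_\pm)$. This orbit is contracting on $[0,n]$, because $\theta_\pm\in G_n$. The orbits of $r_i(\theta_-)$ and $r_i(\theta_+)$ are expanding on $[0,n]$, and they are $o(1)$-close to each other there by Proposition \ref{cross}(i) and (ii). Add them to the configuration, and pass to a further limit. By Proposition \ref{cross}(iv), we obtain
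\[
\bar r_{i-1}\le a_i^-\le\bar r_i\le a_i^+\le\bar r_{i+1},
\]
where the $a_i^\pm$ are lifts of points of $A_\theta$, the $\bar r_i$ are lifts of points of $R_\theta$, and $\bar r_{i+k}=\bar r_i+1$. The inequalities are almost surely strict. Hence the $\bar r_i$ enumerate the lift of $R_\theta$, and both $a_i^+$ and $a_{i+1}^-$ are the unique attracting point between $\bar r_i$ and $\bar r_{i+1}$.
\end{proof}

\section{Parameter Space}\label{param}

\subsection{Parameters satisfying condition (W)}

\begin{proposition}\label{wegner}
In a monotone family, $F_t$ satisfies (W) for almost every $t$.
\end{proposition}

\begin{proof}
Fix $\theta$ and $1\le p,p'\le N$. For fixed $u$, the function $t\mapsto f^{p+p'}_{t,\theta-p\omega}(u)$ increases by at most $CN$ on $J$. Its derivative is a sum of positive terms, one for each step. The step that arrives in the fibre of $\theta$, at the point $x=f^p_{t,\theta-p\omega}(u)$, contributes at least $e^{S_{p'}(\theta,x)}/L$. Integrating over $u$ and substituting $du=e^{S_{-p}(\theta,x)}dx$, we get
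\begin{equation}\label{overlap}
\int_J\int_\T e^{S_{-p}(\theta,x)+S_{p'}(\theta,x)}\,dx\,dt\le CN .
\end{equation}
Suppose that $\theta\in V(N,D)$ for the map $F_t$. Take $x$ as in the definition, with the smallest possible $p$ and $p'$. By Lemma \ref{cont}, $S_{-p}+S_{p'}\ge2D-2$ on an interval of length $cN^{-2}e^{-D}$ around $x$. By \eqref{overlap}, each pair $(p,p')$ therefore accounts for a set of $t$ of measure at most $CN^3e^{-D}$. Hence $\int_J|V(N,D)|\,dt\le CN^5e^{-D}$, and the sum
\[
\sum_{N,D\ge1}N^{-7}D^{-2}e^D\,|V(N,D)|
\]
is finite for almost every $t$. Since $V(N,D)$ is empty for $D>LN$, condition (W) follows.
\end{proof}

\subsection{Parameters with a zero exponent}

Choose bounded lifts of the fibre maps, measurable in $\theta$ and continuous in $t$. The rotation number $\rho(t)=\lim_j(f^j_{t,\theta}(x)-x)/j$ exists for almost every $\theta$ and all $x$, and it does not depend on them; see \cite{DGK}. It is non-decreasing in $t$. Put
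\[
b=\min\Bigl(1,\ \frac{\min\partial_tf_{t,\theta}}{2\max\partial_xf_{t,\theta}}\Bigr).
\]

\begin{proposition}\label{sard}
Let $Z$ be the set of $t$ for which $F_t$ has an ergodic measure with zero exponent. Then $\rho'\ge b/8$ almost everywhere on $Z$. For almost every $t$, the map $F_t$ has no invariant graph with zero exponent.
\end{proposition}

\begin{proof}
The pairs $(t,\mu)$, with $\mu$ ergodic for $F_t$ and of zero exponent, form a Borel set. So do those for which $\mu$ is also carried by a graph. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec}, both projections to $J$ are Lebesgue measurable and admit measurable selections $t\mapsto\mu_t$. Let $\mu_{t,\theta}$ be the conditional measures.

Let $K\subset Z$ be compact, with positive measure and diameter less than $1$, and suppose that $\rho|_K$ is $\Lambda$-Lipschitz. For $t,s\in K$, consider the measure $P_{t,s}=\int\mu_{t,\theta}\otimes\mu_{s,\theta}\,d\theta$ on triples $(\theta,x,y)$. It is invariant when $x$ is iterated by $F_t$ and $y$ by $F_s$. For $t<s$, the integer $\lfloor y_j-x_j\rfloor$ is non-decreasing in $j$. By the ergodic theorem, its mean increment is $\rho(s)-\rho(t)$. Hence, in either order of $t$ and $s$,
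\begin{equation}\label{flux}
P_{t,s}\bigl(\lfloor y_j-x_j\rfloor\text{ changes between times }-T\text{ and }T\bigr)\le2T\Lambda|s-t| .
\end{equation}
If $|y-x|\le b|s-t|$, then $y_j-x_j$ has opposite signs at $j=-1$ and $j=1$. Therefore
\begin{equation}\label{cone}
P_{t,s}\bigl(d(x,y)\le b|s-t|\bigr)\le2\Lambda|s-t| .
\end{equation}

We claim that, for each $t\in K$ and $Y>0$,
\begin{equation}\label{diag}
P_{t,s}\bigl(d(x,y)\le Y|s-t|\bigr)\to0\qquad\text{as }s\to t\text{ in }K .
\end{equation}
By Atkinson's theorem \cite{Atk}, the Birkhoff sums of an integrable function with zero mean are recurrent. So $\sum_{j>0}e^{-S_j}$ and $\sum_{j\le0}e^{-S_j}$ diverge $\mu_t$-almost everywhere. If $|y-x|\le Y|s-t|$, then
\[
y_T-x_T=e^{S_T}\Bigl(y-x+(s-t)\sum_{j=1}^Te^{-S_j}\,\partial_tf_{t,\theta+(j-1)\omega}(x_{j-1})\Bigr)+O_{T,Y}(|s-t|^2).
\]
At time $-T$ there is the same formula, with minus the sum over $-T<j\le0$. Choose $T$ so that both sums exceed $2Y$ outside a set of arbitrarily small $\mu_t$-measure. Off this set, $y_j-x_j$ changes sign between times $-T$ and $T$ when $s$ is close to $t$. Now \eqref{flux} gives \eqref{diag}.

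Fix $t_*\in K$. For $|v|\le b/2$, let $\nu_{\theta,v}$ be the image of $\mu_{t,\theta}(dx)\,dt$ on $K\times\T$ under $(t,x)\mapsto x-v(t-t_*)$. It has mass $|K|$. Define
\[
E(\varepsilon)=\frac1b\int_{-b/2}^{b/2}\int_\T\nu_{\theta,v}\otimes\nu_{\theta,v}\bigl\{(w,w'):d(w,w')\le\varepsilon\bigr\}\,d\theta\,dv .
\]
Consider the contribution of two points $(t,x)$ and $(s,y)$. If $|s-t|\ge2\varepsilon/b$, they contribute only when $d(x,y)\le b|s-t|$, and only for a set of $v$ of measure at most $2\varepsilon/|s-t|$. By \eqref{cone}, such pairs give at most $4\Lambda\varepsilon|K|^2/b$ in total. If $|s-t|<2\varepsilon/b$, they contribute only when $d(x,y)\le2\varepsilon$. These pairs give $o(\varepsilon)$. To see this, apply \eqref{diag} and dominated convergence to the pairs with $|s-t|\ge\varepsilon/Y$, bound the others by $2\varepsilon|K|/Y$, and let $Y\to\infty$. Thus
\begin{equation}\label{energy}
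\limsup_{\varepsilon\to0}E(\varepsilon)/\varepsilon\le4\Lambda|K|^2/b .
\end{equation}

Cutting the circle into arcs of length at most $\varepsilon$, we get $E(\varepsilon)\ge\varepsilon|K|^2/2$ from the Cauchy--Schwarz inequality. Hence $\Lambda\ge b/8$. If $\rho'<b/8$ on a subset of $Z$ of positive measure, then Egorov's theorem would give a set $K$ with $\Lambda<b/8$. This proves the first assertion.

Suppose finally that the $\mu_t$ are carried by graphs for a set of $t$ of positive measure. Since $\rho$ is differentiable almost everywhere, we can choose $K$ in this set, for some finite $\Lambda$. By Lusin's theorem, we may assume that $t\mapsto(\mu_{t,\theta})_\theta$ is continuous on $K$, for convergence in measure with respect to $\theta$. Let $t_*$ be a density point of $K$, and let $\mu_{t_*,\theta}$ have $p$ atoms. Given $\eta>0$, replace $K$ by its intersection with a small closed interval around $t_*$; this does not increase $\Lambda$. Then, on average over $\theta$, at least half of the mass of $\nu_{\theta,v}$ lies within $\eta$ of these atoms. For small $\varepsilon$, this neighbourhood is covered by $3p\eta/\varepsilon$ arcs of length $\varepsilon$. So $E(\varepsilon)\ge\varepsilon|K|^2/(12p\eta)$, which contradicts \eqref{energy} when $\eta$ is small.
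\end{proof}

\subsection{Parameters with simultaneous crossings}

Let $F$ be the map \eqref{add}, with $g$ as in \eqref{probe}. We take one constant $L$ for all these maps, and we use the scales \eqref{scales}. A \emph{mode} is one of the functions $\cos2\pi l\theta$ and $\sin2\pi l\theta$ with $1\le l\le Q$. For $\theta,u,v\in\T$, put
\[
\Delta(\theta,u,v)=f^{2M}_{\theta-2M\omega}(u)-f^{-2M}_{\theta+2M\omega}(v).
\]
This involves a forward segment starting at $u$ and a backward segment starting at $v$. Define $S_j$ along the first for $j\le0$ and along the second for $j\ge0$, with $S_0=0$. The derivative of $\Delta$ with respect to $g$, in the direction of a function $\varphi$, is
\begin{equation}\label{var}
\partial_\varphi\Delta=\sum_{j=-2M+1}^{2M}e^{-S_j}\,\varphi(\theta+(j-1)\omega).
\end{equation}

Let $\mathcal E_m$ be the event that there are a mode $\varphi$ and a point $(\theta,u,v,\tilde u,\tilde v)\in\T^5$ for which $\Delta=\Delta(\theta,u,v)$ and $\tilde\Delta=\Delta(\theta,\tilde u,\tilde v)$ have the following properties.
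\begin{enumerate}[label=(E\arabic*)]
\item The four segments, regarded as orbits of $F$ and of $F^{-1}$ respectively, have rise at most $8Lm$ and total derivative at most $\zeta$.
\item $\Delta$ and $\tilde\Delta$ are within $\zeta$ of $0$ modulo $1$.
\item $|\partial_1\Delta\,\partial_\varphi\tilde\Delta-\partial_\varphi\Delta\,\partial_1\tilde\Delta|\ge e^{-Q}$, where $\partial_1$ is the derivative in the direction of the constant function $1$.
\end{enumerate}

\begin{proposition}\label{minami}
Almost surely, $\mathcal E_m$ occurs for only finitely many $m\in\{m_i\}$.
\end{proposition}

\begin{proof}
Fix the mode $\varphi$, and condition on all coefficients in \eqref{probe} except those of $1$ and $\varphi$. These two form a vector $y\in\R^2$ whose density is at most $e^{\kappa Q}$. Cover the space of the variables $(\theta,u,v,\tilde u,\tilde v,y)$ by $C\zeta^{-1}e^{12Q}$ boxes, with side $\zeta$ in $\theta$ and side $e^{-2Q}$ in the other six variables.

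Consider a box containing a point that satisfies (E1)--(E3), and let $\mathcal J$ be the derivative of $(\Delta,\tilde\Delta)$ with respect to $y$ at that point. By (E1) and \eqref{var}, $\|\mathcal J\|\le e^{O(m)}$, and then (E3) gives $\|\mathcal J^{-1}\|\le e^{Q+O(m)}$. By Lemma \ref{cont}, the following bounds hold throughout the box. The derivative with respect to $y$ differs from $\mathcal J$ by at most $e^{-2Q+O(m)}$. The derivative with respect to $\theta$ is at most $e^{O(m)}$, and those with respect to $u,v,\tilde u,\tilde v$ are at most $C\zeta$. So, if two points of the box satisfy (E2), their coordinates $y$ and $y'$ obey
\[
|\mathcal J(y-y')|\le e^{O(m)}\bigl(\zeta+e^{-2Q}|y-y'|\bigr).
\]
Hence $|y-y'|\le e^{2Q}\zeta$, and each box accounts for a set of $y$ of area at most $Ce^{4Q}\zeta^2$.

Summing over the boxes and the $2Q$ modes, we find that $\mathcal E_m$ has probability at most $\zeta e^{CQ}$. This is summable over $m\in\{m_i\}$, because $Q=o(M^\gamma)$.
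\end{proof}

\section{Proof of the Theorems}\label{final}

\noindent\textbf{Proof of Theorem \ref{thmA}.}
The three cases exclude each other. By Propositions \ref{wegner} and \ref{sard}, for almost every $t$ the map $F=F_t$ satisfies (W) and has no invariant graph with zero exponent. If it has no invariant graph at all, then (a) holds by Proposition \ref{graphs}(i). Otherwise it satisfies (H). If some critical set is empty, then (b) holds by Proposition \ref{empty}. In the remaining case, Proposition \ref{graphs}(ii) gives all of (c) except minimality.

Let $X$ be a non-empty closed invariant set. It supports an ergodic measure, so it contains an invariant graph. After reversing time if necessary, we may assume that this graph is attracting. Apply Proposition \ref{cross}, and let
\[
\mathcal I=\{i\in\Z:\ a_i(\theta_*)\in X_{\theta_*}\}.
\]
This set consists of $k_X$ residue classes modulo $k$. Passing to a subsequence, we may assume that it does not depend on $m$.

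Let $i\in\mathcal I$. For $\theta\in G$, the point $(\theta,\alpha_i(\theta))$ is within $e^{-\chi M/5}$ of $X$. Every point of $I$ is within $\xi$ of $G$, so the whole graph of $\alpha_i$ is within $\xi e^{O(m)}$ of $X$. Since $n=o(M^\gamma)$, its images under $F^s$, for $0\le s\le n$, are within $o(1)$ of $X$. Such an image is a curve over an interval of length $o(1)$, and it joins the heights $x^i_s(\theta_-)$ and $x^i_s(\theta_+)$. By Lemma \ref{sweep}, it follows that $\Pi$-almost surely
\[
[a_i^-,a_{i+1}^-]\subset X_\theta\qquad\text{for all }i\in\mathcal I .
\]
The points $a_i^-$ with $i\in\mathcal I$ already account for all $k_X$ points of $A_\theta\cap X_\theta$. So $i\in\mathcal I$ implies $i+1\in\mathcal I$, and therefore $\mathcal I=\Z$. Thus $X_\theta=\T$ for almost every $\theta$, and $X=\T^2$. \qed

\bigskip\noindent\textbf{Proof of Theorem \ref{thmB}.}
The coefficient $t$ in \eqref{probe} parametrises a monotone family. By Fubini's theorem and Propositions \ref{wegner} and \ref{sard}, almost surely $F$ satisfies (W) and has no invariant graph with zero exponent. (The exceptional set is analytic, and hence measurable.) As above, $F$ then satisfies (a), (b) or (c). By Proposition \ref{minami}, we may also assume that $\mathcal E_m$ occurs for only finitely many $m$.

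Suppose that (c) holds. Then $f$ is not a rotation. The rotation by $1/q(f)$ commutes with $F$ and preserves exponents, so it permutes $A_\theta$. Hence $q(f)$ divides $k$. It remains to show that $f$ commutes with the rotation by $1/k$. We apply Proposition \ref{cross} with $X=\T^2$.

\medskip\noindent\textit{Step 1: $f'$ is constant on $A_\theta$ for almost every $\theta$.}
Suppose not. Over $\theta_+\in G_n$, the $k$ orbits in $A$ are contracting on $[-n,0]$, and they are separated by expanding orbits. So in any limit of their joint empirical measures, they occupy all $k$ points of $A_\theta$. On $[-n,0]$ they are $o(1)$-close to the orbits of the points $\alpha_i(\theta_*)$. Hence there is $c>0$ such that, for all large $m$ under consideration, two of the latter orbits satisfy
\begin{equation}\label{differ}
|\log f'(x_j)-\log f'(\tilde x_j)|\ge c\qquad\text{for some }j\in[-n,-1].
\end{equation}
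Let $\Delta$ and $\tilde\Delta$ be the two corresponding functions $\alpha_i-\beta_i$. By Propositions \ref{cross} and \ref{pure}(ii), they satisfy (E1) and (E2) at $\theta_*$. We shall find a mode that satisfies (E3), and this will be a contradiction.

Let $w_j=e^{-S_j}/\partial_1\Delta$ be the normalised weights in \eqref{var}, and define $\tilde w_j$ in the same way. Put $\vartheta_j=\theta_*+(j-1)\omega$ and
\[
\sigma(\varphi)=\sum_j(w_j-\tilde w_j)\,\varphi(\vartheta_j).
\]
Then $\sigma(1)=0$. Since $\partial_1\Delta$ and $\partial_1\tilde\Delta$ lie in $[1,e^{O(m)}]$, the left side of (E3) is at least $|\sigma(\varphi)|$. For $|j|\le n$, the weights are at least $e^{-Cn}$. Moreover, $w_j/w_{j+1}=f'(x_j)$ and $\tilde w_j/\tilde w_{j+1}=f'(\tilde x_j)$ for $j<0$. So \eqref{differ} gives an index $j_0\in[-n,0]$ with
\[
|w_{j_0}-\tilde w_{j_0}|\ge e^{-Cn}.
\]
For $|j|>Q$ we have $w_j,\tilde w_j\le e^{-\chi|j|}$, by Proposition \ref{pure}(ii).

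Consider the real trigonometric polynomial of degree $Q$ given by
\[
P(\theta)=\prod_{|j|\le Q,\ j\ne j_0}\frac{2\sin\pi(\theta-\vartheta_j)}{2\sin\pi(\vartheta_{j_0}-\vartheta_j)} .
\]
We claim that $\sup|P|\le e^{o(Q)}$. The function
\[
\psi(\theta)=\max\bigl(\log|2\sin\pi\theta|,\ -(\tau+1)\log Q\bigr)
\]
has variation $O(\log Q)$ and integral $O(1/Q)$. Koksma's inequality and the discrepancy bound for Diophantine rotations \cite[Chapter 2]{KuN} show that its Birkhoff sums of length at most $2Q$ are uniformly $o(Q)$. The logarithm of the modulus of the numerator of $P$ is bounded above by two such sums. By the Diophantine condition, the logarithm of the modulus of the denominator is equal to two such sums. This proves the claim.

Since $P(\vartheta_{j_0})=1$ and $P(\vartheta_j)=0$ for the other $|j|\le Q$, and since $n=o(Q)$,
\[
|\sigma(P)|\ge e^{-Cn}-e^{o(Q)-\chi Q}\ge\tfrac12e^{-Cn}.
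\]
The Fourier coefficients of $P$ are at most $e^{o(Q)}$. Hence some mode has $|\sigma(\varphi)|\ge e^{-Cn-o(Q)}\ge e^{-Q}$. So $\mathcal E_m$ occurs for infinitely many $m$, contrary to our assumption.

\medskip\noindent\textit{Step 2: the symmetry.}
Along the orbit of $\alpha_i(\theta)$ we have, for $0\le s\le n$,
\[
\partial_\theta x^i_s(\theta)=\sum_{j=-2M+1}^{s}e^{S_s-S_j}\,g'(\theta+(j-1)\omega).
\]
All the weights $e^{S_s-S_j}$ are at most $e^{Ln+O(m)}$, and those with $j<-M$ are at most $e^{Ln-\chi M}$. For $\theta\in G$, the orbit is within $e^{Ln-\chi M/5}$ of an orbit in $A$ on $[-M,n]$. By Step 1, for almost every $\theta\in G$ the weights with $j\ge-M$ are therefore independent of $i$, up to an error $e^{-\chi M/6}$. It follows that $\partial_\theta x^i_s-\partial_\theta x^{i+1}_s=o(1)$ almost everywhere on $G$. On $I\setminus G$, which has measure at most $\xi$, this difference is at most $e^{Ln+O(m)}$. Integrating from $\theta_-$ to $\theta_+$, we find that
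\[
x^i_s(\theta_+)-x^i_s(\theta_-)\quad\text{is independent of $i$, up to }o(1).
\]
By Lemma \ref{sweep}, $a^-_{i+1}-a_i^-$ is almost surely independent of $i$, and so it equals $1/k$.

Thus $A_\theta$ consists of $k$ equally spaced points for almost every $\theta$. The map $f+g(\theta)$ sends $A_\theta$ onto $A_{\theta+\omega}$ and preserves the cyclic order. So $f(x+1/k)=f(x)+1/k$ for $x\in A_\theta$. Since $F$ is minimal, $A$ is dense in $\T^2$, and this identity holds for every $x$. Hence $k=q(f)$. If $q(f)=1$, then Proposition \ref{graphs}(ii) with $k=1$ says that $F$ synchronises. \qed

\bigskip\noindent\textbf{Proof of Corollary \ref{cor}.}
Choose a lift of $f$ that fixes the attracting point. There are a short closed interval $U$ around this point and $0<t_0\le1/4$ such that $f(U)+s\subset U$ whenever $|s|\le2t_0$. Lift $g$ measurably to $[-1/2,1/2)$, and let $|t|\le t_0$. The integer $\lceil x_j-\max U\rceil$ does not increase at a step where $|g|\le t_0$, and it increases by at most $1$ at any other step. So $\rho(t)\le\varepsilon$, and in the same way $\rho(t)\ge-\varepsilon$. By Proposition \ref{sard}, case (a) occurs on a subset of $[-t_0,t_0]$ of measure at most $16\varepsilon/b$, and $b$ depends only on $f$. The first assertion now follows from Theorem \ref{thmA}.

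In case (b) there is an invariant finite union of disjoint closed curves transverse to the fibres. These curves share one homology class $(p,p')$ with $p\neq0$. The map $F$ sends this class to $(p,p'+p\deg g)$, so $\deg g=0$. \qed

\end{document}
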